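\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{examples}[theorem]{Examples}
\numberwithin{equation}{theorem}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\cone}{cone}
\newcommand{\N}{\mathrm{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}

\begin{document}

\title{A characteristic $p$ dichotomy for the cotangent complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

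\begin{abstract}
Let $R\to S$ be a local homomorphism of Noetherian local rings, and let
$b_n$ be the dimension of the $n$-th homology of its cotangent complex
with coefficients in the residue field. Quillen conjectured that either
$b_n=0$ for all $n\geq 3$ or infinitely many $b_n$ are nonzero, and
Sch\"urg recently proved this in positive characteristic. We show that in
odd residue characteristic the second alternative is much stronger: the
$b_n$ grow exponentially, with bounded gaps. We also show that, with
coefficients in a field of any positive characteristic, both of Quillen's
conjectures on the cotangent complex hold for every homomorphism of
commutative rings, without Noetherian or finite type hypotheses. This last
statement is false in characteristic zero.
\end{abstract}
\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The \emph{Andr\'e--Quillen homology} of a ring map $R\to S$ with
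coefficients in an $S$-module $M$ is
\[
D_n(S/R;M)=H_n(L_{S/R}\otimes^L_S M),
\]
where $L_{S/R}$ is the cotangent complex. Degrees $0$ and $1$ control
lifting along square-zero extensions. Lifting properties say much less
about the higher degrees. For instance, Datta and Olander \cite{DO}
characterize the maps of $\Fp$-algebras with bijective relative Frobenius
by a strong form of formal \'etaleness, and following Bhatt they exhibit
such a map onto a field $k$ whose cotangent complex is $k[2]$.

Quillen \cite[5.6, 5.7]{Qui} predicted that, in the Noetherian setting,
a bounded cotangent complex never reaches beyond degree $2$. The following
is known.

\begin{theorem}\label{thm:known}
Let $R\to S$ be a finite type map of Noetherian rings such that
$D_n(S/R;-)=0$ for $n\gg0$.
\begin{enumerate}[\rm(a)]
\item {\rm(Sch\"urg \cite{Sch})} If $R$ has prime characteristic, then
$D_n(S/R;-)=0$ for $n\geq3$.
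\item {\rm(Avramov \cite{Avr})} If $S$ has finite flat dimension over $R$,
then $D_n(S/R;-)=0$ for $n\geq2$.
\end{enumerate}
\end{theorem}

Maps satisfying the conclusion of (a) are called \emph{quasi-complete
intersections} \cite{AHS}. That conclusion was obtained earlier for
algebra retracts by Avramov and Iyengar \cite{AI}, and for Cohen--Macaulay
$R$ of characteristic $2$ by Turner \cite{Tur}. Theorem~\ref{thm:known}
leaves two things unexplained.

\begin{question}
How large must the cotangent complex of a map be if the map is not a
quasi-complete intersection? And are the finiteness hypotheses in
Theorem~\ref{thm:known} needed in positive characteristic?
\end{question}

Our main result answers the first part for odd $p$.

\begin{theorem}[Theorem~\ref{thm:growth}]\label{intro:growth}
Let $R\to S$ be a local homomorphism of Noetherian local rings such that
the residue field $k$ of $S$ has characteristic $p>2$. Put
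$b_n=\dim_kD_n(S/R;k)$. Exactly one of the following holds.
\begin{enumerate}[\rm(a)]
\item $b_n=0$ for all $n\geq3$.
\item There are an integer $g$ and a real number $\alpha>1$ such that
\[
b_{n+1}+\dots+b_{n+g}\geq\alpha^n\qquad\text{for all }n\gg0.
\]
\end{enumerate}
\end{theorem}

Thus (a) holds as soon as the $b_n$ are bounded, or grow subexponentially,
or have arbitrarily long runs of zeros. The rings may have mixed
characteristic. The statement is modeled on the dichotomy for the rational
homotopy groups of a finite complex \cite{FHT}. For maps of finite flat
dimension, Avramov \cite{Avr} proved exponential lower bounds for the
deviations, and Briggs and Iyengar \cite{BI} proved rigidity of
Andr\'e--Quillen homology. We know of no earlier growth theorem without a
hypothesis on the map.

The answer to the second part is that no finiteness is needed, provided
that the coefficients are a field.

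\begin{theorem}[Theorem~\ref{thm:vanishing}]\label{intro:vanishing}
Let $R\to S\to k$ be arbitrary maps of commutative rings, where $k$ is a
field of characteristic $p>0$. Suppose that $D_n(S/R;k)=0$ for $n\gg0$.
\begin{enumerate}[\rm(a)]
\item One has $D_n(S/R;k)=0$ for all $n\geq3$.
\item If $\Tor^R_n(S,k)=0$ for $n\gg0$, then also $D_2(S/R;k)=0$.
\end{enumerate}
\end{theorem}

Theorem~\ref{intro:vanishing} fails in characteristic $0$, and its analog
for flat dimension fails in characteristic $p$; see
Examples~\ref{eg:sharp}. What is new here is the removal of the finiteness
hypotheses; the Noetherian case belongs to Sch\"urg and Avramov. Our proof
does not use their results. It is also effective, and yields the following
bound, which is needed for Theorem~\ref{intro:growth} and includes $p=2$.

\begin{theorem}[Theorem~\ref{thm:gaps}]\label{intro:gaps}
Let $R\to S$ be a local homomorphism of Noetherian local rings with
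residue characteristic $p>0$. There is a constant $c$ such that, if
$b_n\neq0$ and $n\geq3$, then $b_i\neq0$ for some $i$ with
$n<i\leq(p+1)n+c$.
\end{theorem}

The proof of Theorems~\ref{intro:vanishing} and~\ref{intro:gaps} uses one
homotopy operation for each power $q$ of $p$, namely the iterated
suspension of Cartan's divided power $\gamma_q$ \cite{Car}. It multiplies
polynomial degree by $q$, but raises homological degree by only $2q-2$.
We apply it to a chain in a simplicial resolution of $S$. The boundary of
the result has such high polynomial degree that it can be removed modulo a
large power of the maximal ideal. This conflicts with an Artin--Rees
property of the Koszul complex. The argument involves only finitely many
elements of $R$, which is why it works for all rings. The relevance of
such operations was discovered by Andr\'e \cite{And77}, and Turner
\cite{Tur} proposed to attack Quillen's conjecture through their
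nilpotence. That suspended operations lift through an adic filtration is
also the mechanism of \cite[\S4]{Sch}.

Theorem~\ref{intro:growth} needs a different idea. We estimate the stable
homotopy of the derived fiber $k\otimes^L_RS$ in two ways. It is computed
by a spectral sequence starting from the tensor product of $D_*(S/R;k)$
with the space of all stable operations. A vanishing line, similar to
Backelin's bound on the rate of a graded algebra \cite{Bac}, shows that
almost all of this must cancel. On the other hand, every differential
raises polynomial degree, and for odd $p$ more than half of the stable
operations at a suitable scale have the same polynomial degree. So the
cancellation is impossible unless the $b_n$ grow exponentially. The use of
Poincar\'e series of Eilenberg--MacLane spaces near $t=1$ goes back to
Serre \cite{Ser53}.

\section{Preliminaries}

Rings are commutative and $p$ is a prime. For a simplicial abelian group
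$M$ we write $\partial=\sum(-1)^jd_j$. The normalized complex is
$\N_iM=\bigcap_{j>0}\ker d_j$, with differential $d_0$. The functor $\N$
is exact, and $\N M$ is isomorphic to $M$ modulo degenerate elements. For
a real number $c$, we say that $M$ is \emph{$c$-connective} if $\pi_iM=0$
for $i<c$, and has \emph{dimension $\leq c$} if $\N_iM=0$ for $i>c$.
Functors are applied levelwise. Dimension bounds add under tensor
products, and so do connectivity bounds if one factor is levelwise flat.

The Postnikov section $\tau_{\leq\nu}M$ is the quotient of $M$ by the
elements killed by all simplicial operators with target $M_\nu$. It has
dimension $\leq\nu+1$, the same homotopy as $M$ in degrees $\leq\nu$, and
no other homotopy. The functor $\tau_{\leq\nu}$ is additive and takes
simplicial rings to simplicial rings.

Let $K(m)$ be the simplicial abelian group with $\N K(m)=\Z[m]$. Let
$C(m)$ be the contractible one whose normalized complex is
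$\Z\xrightarrow{1}\Z$ in degrees $m,m-1$. In both cases $\iota$ denotes
the generator in degree $m$. There is a levelwise split exact sequence
\[
0\to K(m-1)\to C(m)\to K(m)\to0.
\]
A map $C(m)\to M$ is the same as an element $x\in\N_mM$, and its
restriction to $K(m-1)$ corresponds to $d_0x$.

\subsection{Symmetric powers}
For a free abelian group $M$ and $r\geq1$, the two Koszul complexes of
\cite[I.4.3.1]{Ill} splice along $\Lambda^rM$ to a natural exact sequence
\[
0\to\Gamma^rM\to T_1M\to\dots\to T_{2r-2}M\to\Sym^rM\to0,
\tag{K}\label{eq:koszul}
\]
where $T_a=\Gamma^{r-a}\otimes\Lambda^a$ and
$T_{r-1+a}=\Lambda^{r-a}\otimes\Sym^a$ for $1\leq a\leq r-1$. The next two
lemmas are classical \cite{Car,DP}. We include proofs in the form that we
need.

\begin{lemma}\label{lem:sym}
Let $m\geq2$, and let $W$ be a levelwise free simplicial abelian group
with $W_i=0$ for $i<m$. For $r\geq1$, $T_jW$ is $(m+j)$-connective,
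$\Lambda^rW$ is $(m+r-1)$-connective and $\Sym^rW$ is
$(m+2r-2)$-connective. Moreover, $\Sym^rK(1)$ is acyclic for $r\geq2$.
\end{lemma}

\begin{proof}
Each $\Gamma^aW$ with $a\geq1$ vanishes in degrees $<m$. By induction on
$r$, $T_aW$ is $(2m+a-1)$-connective and $T_{r-1+a}W$ is
$(2m+r+a-3)$-connective. Since $m\geq2$, this gives the first claim. Break
\eqref{eq:koszul} into sequences $0\to Z_{j-1}\to T_j\to Z_j\to0$.
Inductively $Z_jW$ is $(m+j)$-connective, and $Z_{r-1}=\Lambda^r$,
$Z_{2r-2}=\Sym^r$. Finally, $\Sym C(1)$ is a free resolution of $\Z$ over
$\Sym K(0)=\Z[y]$. Hence $\pi_*\Sym K(1)=\Tor^{\Z[y]}_*(\Z,\Z)$, which
lives in polynomial degrees $0$ and $1$.
\end{proof}

\begin{lemma}\label{lem:chain}
Let $n\geq3$, let $q>1$ be a power of $p$, and put $\nu=n+2q-2$. There is
an element $v\in(\Sym^qC(n))_\nu$ with $\partial v\in\Sym^qK(n-1)$ whose
image in $\Fp\otimes\Sym^qK(n)$ is a cycle but not a boundary.
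\end{lemma}

\begin{proof}
For each functor $T$ in \eqref{eq:koszul}, with $r=q$, put
$\overline T=T(C(n))/T(K(n-1))$. These quotients again form an exact
sequence. As $T(C(n))$ is contractible, $\overline{T_j}$ is
$(n+j)$-connective by Lemma~\ref{lem:sym}. So in the commutative square of
iterated connecting maps
\[
\begin{array}{ccc}
\pi_\nu\overline{\Sym^q}&\longrightarrow&\pi_n\overline{\Gamma^q}\\
\downarrow&&\downarrow\\
\pi_\nu(\Fp\otimes\Sym^qK(n))&\longrightarrow&
\pi_n(\Fp\otimes\Gamma^qK(n))
\end{array}
\]
the top arrow is surjective. We must show that the left arrow is nonzero,
and it suffices to show that the right one is. For $M$ free of finite
rank, the transpose of the $q$-th power map $M^\vee/p\to\Sym^q(M^\vee/p)$
is a natural homomorphism $\Gamma^qM\to M/p$ with $\gamma_q(x)\mapsto x$.
The element $\gamma_q(\iota)$ is a cycle of $\overline{\Gamma^q}$, and its
image in $\pi_n(K(n)/p)=\Fp$ is the generator.
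\end{proof}

For a field $k$, the groups $\pi_*(k\otimes\Sym^rK(m))$ are the reduced
homology groups of the quotient of symmetric products
$SP^r(S^m)/SP^{r-1}(S^m)$. The following computation is used only in
Section~\ref{sec:growth}.

\begin{theorem}[Nakaoka \cite{Nak}; see also \cite{Mil,MP}]
\label{thm:nakaoka}
Let $k$ be a field of characteristic $p>2$, and let $m\geq2$, $r\geq1$ and
$i<m$. Then $\pi_{m+i}(k\otimes\Sym^rK(m))=0$ unless $r=p^j$ for some
$j\geq0$. In that case its dimension is the number $a_{j,i}$ of Steenrod
monomials $\beta^{\epsilon_1}P^{s_1}\cdots\beta^{\epsilon_j}P^{s_j}$ of
degree $i$ with $\epsilon_l\in\{0,1\}$, $s_l\geq ps_{l+1}+\epsilon_{l+1}$
and $s_j\geq1$.
\end{theorem}

Here $\beta$ has degree $1$ and $P^s$ has degree $2s(p-1)$. The smallest
monomial has degree $2(p^j-1)$. Raising $s_l$ by one, and the preceding
entries as required, adds $2(p^l-1)$ to the degree. Raising $\epsilon_l$
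adds $2p^{l-1}-1$. Hence
\[
A_j(t):=\sum_ia_{j,i}t^i
=t^{2(p^j-1)}\prod_{l=1}^j\frac{1+t^{2p^{l-1}-1}}{1-t^{2(p^l-1)}}.
\tag{P}\label{eq:poincare}
\]

\subsection{Cellular algebras}
A \emph{cellular $R$-algebra} $P$ is a simplicial $R$-algebra built from a
polynomial ring over $R$, whose variables are the \emph{$0$-cells}, by
attaching cells in order of increasing dimension. To attach an $m$-cell is
to form a pushout along $\Sym K(m-1)\to\Sym C(m)$. Thus an $m$-cell is an
element $x\in\N_mP$, and each $P_i$ is the polynomial ring over $R$ on the
degeneracies of the cells. Every simplicial $R$-algebra $S$ has a
\emph{cellular resolution}, that is, a weak equivalence $P\to S$ with $P$
cellular, and then $D_i(S/R;M)=\pi_i(\Omega_{P/R}\otimes_PM)$; see
\cite{And74,Iye}.

\begin{lemma}\label{lem:ideals}
Let $P$ be a cellular $R$-algebra with no $0$-cells and with $e\leq\infty$
cells of dimension $1$. Let $M\subset P$ be a simplicial submodule of the
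form $M_i=\bigoplus_\mu\fa_{\deg\mu}\,\mu$, where $\mu$ runs over the
monomials of $P_i$ and the $\fa_b$ are ideals of $R$. If $\fa_b=0$ for
$b<r$, then $M$ is $\max(r,2r-e)$-connective.
\end{lemma}

\begin{proof}
By induction on dimension, give each cell $x$ and its degeneracies a
positive integer weight exceeding the weight of every monomial in $d_0x$.
Then $M$ has an exhaustive increasing filtration by weight, with
associated graded $\bigoplus_{b\geq r}\fa_b\otimes_\Z\Sym^bW$, where
$W=\bigoplus_xK(\dim x)$. Write $W=K(1)^{\oplus e}\oplus W'$. By
Lemma~\ref{lem:sym}, up to acyclic summands $\Sym^bW$ is a sum of terms
$K(1)^{\otimes a}\otimes\Sym^{b-a}W'$ with $a\leq\min(b,e)$. Such a term
is $(2b-a)$-connective.
\end{proof}

If $G$ is an augmented simplicial algebra over a field $k$, we write
$I(G)$ for its augmentation ideal. If $G_0=k$, there is a unique
augmentation. For cellular $G$ with $G_0=k$, Lemma~\ref{lem:ideals} shows
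that $I(G)^w$ is $w$-connective. This is a case of Quillen's convergence
theorem \cite{Qui}. We also recall the construction of minimal models.

\begin{lemma}\label{lem:minimal}
A simplicial $k$-algebra $G$ with $G_0=k$ has a cellular resolution
$F\to G$ with no $0$-cells such that $d_0x\in I(F)^2$ for every cell $x$.
Consequently $I(F)/I(F)^2=\bigoplus_xk\otimes K(\dim x)$, and the number
of $m$-cells is $\dim_kD_m(G/k;k)$.
\end{lemma}

\begin{proof}
Start with $F^{(0)}=k$. Suppose that $\cone(F^{(m-1)}\to G)$ is
$m$-connective. Represent a basis of its $\pi_m$ by pairs $(z,y)$, where
$z\in\N_{m-1}F^{(m-1)}$ is a cycle, $y\in\N_mG$ and $z\mapsto d_0y$. For
$m=1$ this forces $z=0$. Form $F^{(m)}$ by attaching, for each pair, a
cell $x$ with $d_0x=z$ and $x\mapsto y$.

Filter $F^{(m)}/F^{(m-1)}$ by degree in the new variables. The graded
pieces are $F^{(m-1)}\otimes\Sym^b(\bigoplus K(m))$ for $b\geq1$. They are
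$m$-connective, and $(m+1)$-connective if $b\geq2$. So
$\pi_m(F^{(m)}/F^{(m-1)})$ is spanned by the new cells, and therefore maps
isomorphically onto $\pi_m\cone(F^{(m-1)}\to G)$. It follows that
$\cone(F^{(m)}\to G)$ is $(m+1)$-connective, and that the boundary map
from its $\pi_{m+1}$ to $\pi_m(F^{(m)}/F^{(m-1)})$ is zero. Hence the
cycles $z$ used at the next step have no linear part.
\end{proof}

\section{Vanishing for arbitrary rings}

We allow $S$ to be simplicial, as in Turner's extension of Quillen's
conjectures \cite{Tur}.

\begin{theorem}\label{thm:vanishing}
Let $R$ be a ring, let $S$ be a simplicial $R$-algebra with $\pi_iS=0$ for
$i\gg0$, and let $\pi_0S\to k$ be a map to a field of characteristic
$p>0$. Suppose that $D_i(S/R;k)=0$ for $i\gg0$.
\begin{enumerate}[\rm(a)]
\item One has $D_i(S/R;k)=0$ for all $i\geq3$.
\item If $\pi_i(k\otimes^L_RS)=0$ for $i\gg0$, then also $D_2(S/R;k)=0$.
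\end{enumerate}
\end{theorem}

The proof rests on a lifting lemma and on an effective form of (a).

\subsection{A lifting lemma}
Fix a field $k$ and integers $\nu\geq n\geq2$. Put
$E_r=\tau_{\leq\nu}(k\otimes\Sym^rK(n))$. We regard
$E_{\leq q}=E_0\oplus\dots\oplus E_q$ as a quotient of the graded
simplicial ring $\bigoplus_rE_r$.

\begin{lemma}\label{lem:lifting}
Let $F$ be an augmented cellular $k$-algebra and $I=I(F)$. Suppose that
$\pi_i(I/I^2)=0$ for $n+3\leq i\leq\nu+1$. For every $q\geq1$ and every
$k$-linear simplicial map $\lambda\colon I/I^2\to k\otimes K(n)$, there is
a map of augmented simplicial $k$-algebras $\psi\colon F\to E_{\leq q}$
whose component $I\to E_1$ is induced by $\lambda$.
\end{lemma}

\begin{proof}
The case $q=1$ is clear. Given $F\to E_{\leq q-1}$ with $q\geq2$, let
$F'=F\times_{E_{\leq q-1}}E_{\leq q}$ and $I'=I(F')$. The kernel of
$F'\to F$ is $E_q$, and it is killed by $I'$. Each $F'_i\to F_i$ has a
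section because $F_i$ is a polynomial ring. Hence
\[
0\to E_q\to I'/I'^2\to I/I^2\to0
\]
is exact. By Lemma~\ref{lem:sym}, $\pi_iE_q=0$ unless $n+2\leq i\leq\nu$,
so all connecting maps $\pi_{i+1}(I/I^2)\to\pi_iE_q$ vanish. A short exact
sequence of complexes of vector spaces with zero connecting maps splits.
Choose a simplicial retraction $I'/I'^2\to E_q$. Then
$k\oplus\ker(I'\to E_q)$ is a simplicial subalgebra of $F'$ that maps
isomorphically onto $F$. This gives the lift.
\end{proof}

Note that $\psi$ kills $I^{q+1}$, and that
$\psi(y_1\cdots y_q)=\lambda(y_1)\cdots\lambda(y_q)$ for
$y_1,\dots,y_q\in I_i$.

\subsection{Gaps in Andr\'e--Quillen homology}
Let $(R,\m,k)$ be a local ring, not necessarily Noetherian, with
$\operatorname{char}k=p$. Let $P$ be a cellular $R$-algebra with no
$0$-cells such that $d_0x\in\m$ for each $1$-cell $x$. Put
\[
\n=\ker(P\to k),\qquad \fd=\m P+\n^2,\qquad
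D_i=D_i(P/R;k)=\pi_i(\n/\fd).
\]
Thus $\fd$ consists of the polynomials whose constant and linear
coefficients lie in $\m$.

\begin{proposition}\label{prop:key}
Suppose that $\pi_iP=0$ for $i>a$, where $a\geq0$, and that $D_n\neq0$ for
some $n\geq3$. There is a constant $c\geq0$ such that, for every power $q$
of $p$ with $2q\geq n+c$, one has $D_i\neq0$ for some $i$ with
$n+3\leq i\leq n+2q-1$. If $R$ is Noetherian and $P$ has finitely many
$1$-cells, then $c$ can be chosen independently of $n$.
\end{proposition}

\begin{proof}
Choose $x\in\N_n\n$ whose image in $\n/\fd$ is a cycle but not a boundary.
Then $d_0x\in\fd$. Put $F=k\otimes_RP$ and $I=I(F)$, so that
$I/I^2=\n/\fd$.

\emph{Step 1: the constant.} There is a finite set of cells such that $x$,
and $d_0y$ for each $y$ in the set, involve only degeneracies of cells in
the set. Take the subring of $R$ generated by the coefficients of these
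polynomials, and localize it at the contraction of $\m$. We get a
Noetherian local subring $(R',\m')$ of $R$ and a cellular $R'$-algebra
$P'\subset P$ containing $x$, with a finite number $e$ of $1$-cells. Under
the hypotheses of the last assertion, take $R'=R$ and $P'=P$ instead.
Define $\fd'\subset P'$ as above. Then $\fd'=\fd\cap P'$, so
$d_0x\in\fd'$.

Let $\mathcal K$ be the Koszul complex over $R'$ on a set of $d$
generators of $\m'$. For $h>d$, its subcomplex with terms
$\m'^{\,h-i}\mathcal K_i$ is the degree $h$ part of the Koszul complex on
the corresponding generators of the Rees algebra of $\m'$. The homology of
the latter complex is finitely generated over $R'$. So the subcomplex is
exact for $h\gg0$, an observation of Serre \cite{Ser00}. Fix such an $h$,
and let $\overline{\mathcal K}$ be the quotient of $\mathcal K$ by this
subcomplex. Put
\[
c=4h+e+a+d.
\]
Let $q$ be a power of $p$ with $2q\geq n+c$, and put $\nu=n+2q-2$.

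\emph{Step 2: a cycle modulo $\m'^{\,h}$.} The element $x$ defines a map
of simplicial rings $f\colon\Sym C(n)\to P'$ that sends $K(n-1)$ into
$\fd'$. For $v$ as in Lemma~\ref{lem:chain}, the cycle $\partial f(v)$ of
degree $\nu-1$ therefore lies in $\fd'^{\,q}$. Levelwise,
\[
\fd'^{\,q}=\bigoplus_\mu\m'^{\,\max(0,\,q-\lfloor\deg\mu/2\rfloor)}\mu.
\]
Modulo $\m'^{\,h}$, only monomials of degree at least $2(q-h+1)$ remain.
By Lemma~\ref{lem:ideals}, the image of $\fd'^{\,q}$ in $P'/\m'^{\,h}P'$
is $(4(q-h+1)-e)$-connective. By the choice of $c$ it is $\nu$-connective.
Hence there is $w\in(\fd'^{\,q})_\nu$ such that
\[
\zeta=f(v)-w
\]
is a cycle of $P'/\m'^{\,h}P'$.

\emph{Step 3: the image of $\zeta$ in $F$ is a boundary.} Here we regard
$P$ and $P'$ as chain complexes. The map $R'/\m'^{\,h}\to k$ factors as
$\overline{\mathcal K}_0\to\overline{\mathcal K}\to k$, and
$\mathcal K\to\overline{\mathcal K}$ is a quasi-isomorphism. Since $P'$ is
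free over $R'$, the class of $\zeta$ in $\pi_\nu F$ comes from
$H_\nu(\mathcal K\otimes_{R'}P')$. The map $\mathcal K\otimes_{R'}P'\to F$
factors through $\mathcal K\otimes_{R'}P$, which has no homology above
degree $a+d$. As $\nu>a+d$, the class is zero.

\emph{Step 4: conclusion.} Suppose that $D_i=0$ for $n+3\leq i\leq\nu+1$.
As $x$ is nonzero in $\pi_n(I/I^2)$, there is a map
$\lambda\colon I/I^2\to k\otimes K(n)$ with $\lambda(x)=\iota$. Let
$\psi\colon F\to E_{\leq q}$ be given by Lemma~\ref{lem:lifting}. The
image of $w$ in $F$ lies in $I^{2q}$, so $\psi(w)=0$. Also $\psi(f(v))$ is
the image of $v$ in the summand $E_q$. It is not a boundary, by
Lemma~\ref{lem:chain}. This contradicts Step 3.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
Let $P\to S$ be a cellular resolution.

(a) Regard $P$ as a cellular $P_0$-algebra with no $0$-cells, and localize
it at the kernel of $P_0\to k$. The homotopy stays bounded. The groups
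$D_i$ with $i\geq2$ are unchanged, up to extension of scalars from the new
residue field to $k$. If one of them were nonzero for some $i\geq3$, then
infinitely many would be, by Proposition~\ref{prop:key}.

(b) Let $F=k\otimes_RP$, with its augmentation to $k$, and $I=I(F)$. After
a translation, the $0$-cells lie in $I$. Suppose that $D_2\neq0$. Choose
$x\in\N_2I$ with $d_0x\in I^2$ and $\lambda\colon I/I^2\to k\otimes K(2)$
with $\lambda(x)=\iota$. Choose a cellular subalgebra $F'$ with finitely
many cells that contains $x$, and let $y_1,\dots,y_r$ be its $0$-cells.
They form a regular sequence in each $F_i$, so
$\overline F=F/(y_1,\dots,y_r)$ has bounded homotopy.

The algebra $\overline{F'}=F'/(y_1,\dots,y_r)$ has no $0$-cells, so
$I(\overline{F'})^2$ is $2$-connective. Thus $d_0x=d_0w$ in
$\overline{F'}$ for some $w\in\N_2(I(\overline{F'})^2)$. The cycle $x-w$
defines a map $k\otimes\Sym K(2)\to\overline F$. By (a), we may apply
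Lemma~\ref{lem:lifting} with $n=2$, any $q$, and $\nu=2q$. The resulting
map $\psi$ kills the $y_i$, because $E_{\leq q}$ equals $k$ in simplicial
degree $0$. The composite
\[
k\otimes\Sym^qK(2)\to\overline F\xrightarrow{\psi}E_{\leq q}
\]
is the canonical map onto the summand $E_q$, so it is injective on
$\pi_{2q}$. But $\pi_*(k\otimes\Sym K(2))$ is the divided power algebra on
$\iota$ \cite{Car}, so $\pi_{2q}(k\otimes\Sym^qK(2))=k$. Hence
$\pi_{2q}\overline F\neq0$ for all $q$, a contradiction.
\end{proof}

Since a formally \'etale map has $D_0=D_1=0$, the example from \cite{DO}
recalled in the introduction is of the only possible bounded kind.

\begin{corollary}
Let $R\to S$ be a formally \'etale map of $\Fp$-algebras, and let $S\to k$
be a map to a field. The homology of $L_{S/R}\otimes^L_Sk$ is either
concentrated in degree $2$ or unbounded. If $S$ is flat over $R$, it is
either zero or unbounded.\qed
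\end{corollary}

\begin{examples}\label{eg:sharp}
We show that both hypotheses on the coefficients in
Theorem~\ref{intro:vanishing} are needed.
\begin{enumerate}[(a)]
\item Let $m\geq3$ be odd, let
$V=\Q[x_1^{1/2^\infty},\dots,x_m^{1/2^\infty}]$, and let $R=V\oplus M$ be
the trivial square-zero extension by $M=H^m_{(x_1,\dots,x_m)}(V)$. We have
$\Q\otimes^L_V\Q=\Q$, so $L_{\Q/V}=0$. Therefore
$L_{\Q/R}\simeq L_{\Q/A}$ for $A=\Q\otimes_V^LR$. The \v Cech complex
shows that $\Q\otimes^L_VM\simeq\Q[m]$. As $m$ is odd and the
characteristic is $0$, it follows that $A\simeq\Q\otimes\Sym K(m)$. Hence
$L_{\Q/R}\simeq\Q[m+1]$. Compare \cite{And96}.

\item Let $S=\Fp[y_1,\dots,y_m,x_1,x_2,\dots]/(x_1^2,x_2^2,\dots)$ and
$\overline S=S/(y_1,\dots,y_m)$. Let $M\neq0$ be the colimit of
$\overline S\xrightarrow{x_1}\overline S\xrightarrow{x_2}\cdots$. It has
flat dimension $m$, since $\Tor_m^S(M,\overline S)=M$. On the $r$-th
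derived symmetric power the transition maps are $x_i^r$, so this power of
$M$ vanishes for $r\geq2$. The derived symmetric algebra on $M$ is thus
the ordinary ring $R=S\oplus M$, and $L_{S/R}\simeq M[1]$ has flat
dimension $m+1$.
\end{enumerate}
\end{examples}

\section{Growth for Noetherian rings}\label{sec:growth}

In this section $R\to S$ is a local homomorphism of Noetherian local
rings, the residue field $k$ of $S$ has characteristic $p$, and
$b_n=\dim_kD_n(S/R;k)$.

By \cite{AFH}, the map $R\to\widehat S$ factors as $R\to R'\to\widehat S$,
where $R'$ is a complete Noetherian local ring, the first map is flat with
regular closed fiber, and the second is surjective. One has
$D_i(R'/R;k)=0$ for $i\geq2$ and $D_i(\widehat S/S;k)=0$ for all $i$. So
$D_n(S/R;k)\cong D_n(\widehat S/R';k)$ for $n\geq3$. Both theorems below
concern only these degrees. \emph{We may therefore assume from now on that
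$R$ is complete and that $R\to S$ is surjective.} Then $b_0=0$ and all
$b_n$ are finite.

\begin{theorem}\label{thm:gaps}
There is a constant $c$ such that, if $b_n\neq0$ and $n\geq3$, then
$b_i\neq0$ for some $i$ with $n<i\leq(p+1)n+c$. In particular, if
$b_n\neq0$ for some $n\geq3$, then there is $\epsilon>0$ such that
$\sum_{m\leq x}b_m\geq\epsilon\log x$ for $x\gg0$.
\end{theorem}

\begin{proof}
The ring $S$ has a cellular resolution with no $0$-cells and finitely many
$1$-cells. Let $c_0$ be the uniform constant of
Proposition~\ref{prop:key}. The least power $q$ of $p$ with $2q\geq n+c_0$
satisfies $2q<p(n+c_0)$, so we can take $c=pc_0$. The last assertion
follows by iteration.
\end{proof}

\begin{theorem}\label{thm:growth}
Suppose that $p$ is odd and that $b_n\neq0$ for some $n\geq3$. There are
an integer $g$ and a real number $\alpha>1$ such that
$b_{n+1}+\dots+b_{n+g}\geq\alpha^n$ for all $n\gg0$.
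\end{theorem}

We first construct a good model of the derived fiber. From it we derive a
system of inequalities among the $b_n$, which we then analyze.

\subsection{A model for the derived fiber}

\begin{proposition}\label{prop:model}
There are a simplicial $k$-algebra $G$ with $G_0=k$ and an integer
$s\geq1$ such that:
\begin{enumerate}[\rm(a)]
\item $D_m(G/k;k)\cong D_m(S/R;k)$ for all $m$;
\item $\N_mG\subset I(G)^{\lceil m/s\rceil}$ for all $m\geq1$;
\item $I(G)^w$ is $(w/s)$-connective for all $w\geq1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $R$ as a quotient of a regular local ring $Q$ of dimension $d\geq1$.
Choose cellular resolutions $P_R\subset P_S$ of $R$ and $S$ over $Q$,
without $0$-cells, such that $P_S$ is obtained by attaching cells to
$P_R$. Put $A=k\otimes_QP_R$ and $B=k\otimes_QP_S$. Their homotopy groups
are $\Tor^Q_*(k,R)$ and $\Tor^Q_*(k,S)$, which vanish above degree $d$.
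Since $I(A)^{d+1}$ and $I(B)^{d+1}$ are $(d+1)$-connective, the maps
\[
A\to\overline A=\tau_{\leq d}(A/I(A)^{d+1}),\qquad
B\to\overline B=\tau_{\leq d}(B/I(B)^{d+1})
\]
are weak equivalences. They are compatible with $A\to B$.

Let $G$ be the diagonal of the bar construction
$[r]\mapsto\overline B\otimes_k\overline A^{\otimes r}$. It is a model for
\[
\overline B\otimes^L_{\overline A}k\simeq B\otimes_Ak
=(P_S\otimes_{P_R}R)\otimes_Rk.
\]
As $P_S\otimes_{P_R}R$ is a cellular resolution of $S$ over $R$, this
proves (a).

Filter each algebra by the powers of its augmentation ideal. After
normalizing in the bar direction, the term of $\gr^wG$ in bar degree $r$
is the sum of the tensor products
\[
\gr^{w_0}\overline B\otimes\gr^{w_1}\overline A\otimes\dots\otimes
\gr^{w_r}\overline A
\]
with $\sum w_l=w$, $0\leq w_0\leq d$ and $1\leq w_l\leq d$ for $l\geq1$.
Each factor with $w_l>0$ is $1$-connective and has dimension $\leq d+1$.
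The number of such factors lies between $w/d$ and $w$, and $r\leq w$. So
$\gr^wG$ is $(w/d)$-connective and has dimension $\leq(d+2)w$. The
filtration is finite in each simplicial degree. Hence (b) and (c) hold
with $s=d+2$.
\end{proof}

For any augmented simplicial $k$-algebra $G$, the \emph{suspension}
$\Sigma G$ is the diagonal of the bar construction
$[r]\mapsto G^{\otimes r}$. Since $k$ is a field, $\Sigma$ preserves weak
equivalences. Also
$I(\Sigma G)/I(\Sigma G)^2=K(1)\otimes I(G)/I(G)^2$.

\begin{lemma}\label{lem:suspension}
Let $c>0$. If $I(G)^w$ is $cw$-connective for all $w\geq1$, then
$I(\Sigma^uG)^w$ is $(cw+u)$-connective for all $w\geq1$ and $u\geq0$.
\end{lemma}

\begin{proof}
It suffices to treat one suspension, assuming that $I^w=I(G)^w$ is
$(cw+u)$-connective for all $w\geq1$. After normalizing in the bar
direction, $I(\Sigma G)^w$ is zero in bar degree $0$. In bar degree
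$r\geq1$ it is
\[
Y_{r,w}=\sum_{w_l\geq1,\ \sum w_l\geq w}
I^{w_1}\otimes\dots\otimes I^{w_r}\subset I^{\otimes r}.
\]
For $r\geq2$, filtering the first factor gives a finite filtration of
$Y_{r,w}$. Its quotients are $(I^l/I^{l+1})\otimes Y_{r-1,w-l}$ for
$1\leq l<w$, and $I^w\otimes I^{\otimes(r-1)}$. By induction on $r$, each
$Y_{r,w}$ is $(cw+u)$-connective. Since $r\geq1$, the diagonal is
$(cw+u+1)$-connective.
\end{proof}

\subsection{Inequalities from stable homotopy}
Assume from now on that $p$ is odd. With $a_{j,i}$ as in
Theorem~\ref{thm:nakaoka}, put
\[
e_{j,n}=\sum_{m\geq1}b_m\,a_{j,n-m}.
\]

\begin{proposition}\label{prop:morse}
There is a constant $C>0$ such that, for all $n\geq1$ and $J\geq0$,
\begin{equation}\label{eq:morse}
e_{J,n}\leq\sum_{j<J}e_{j,n+1}+\sum_{j>J}e_{j,n-1}+h_n,
\qquad\text{where}\quad
h_n=\sum_{j,m\,:\,p^jm\leq Cn}b_m\,a_{j,n-m}.
\end{equation}
\end{proposition}

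\begin{proof}
Take $G$ and $s$ from Proposition~\ref{prop:model}, and $F\to G$ from
Lemma~\ref{lem:minimal}. Thus $F$ has $b_m$ cells of dimension $m$. Fix
$n$, and put $u=n+2$ and $X=I(\Sigma^uF)$. For a simplicial vector space
$M$, write $|M|_i=\dim_k\pi_{u+i}M$. We bound $|X|_n$ from below and from
above.

\emph{The lower bound.} Since $\Sigma^uF$ is levelwise a polynomial ring,
$X^r/X^{r+1}=\Sym^r_k(\bigoplus_xW_x)$. Here $x$ runs over the cells of
$F$, and
\[
W_x=k\otimes K(1)^{\otimes u}\otimes K(\dim x)\simeq k\otimes K(u+\dim x).
\]
So $X^r/X^{r+1}$ is the sum of the terms $\bigotimes_x\Sym_k^{r_x}W_x$
with $\sum r_x=r$. A term involving two different cells is
$(2u+2)$-connective, and does not contribute to $|\cdot|_i$ for
$i\leq n+1$. In these degrees, the terms involving one cell are covered by
Theorem~\ref{thm:nakaoka}. Hence, for $i\leq n+1$,
\[
|X^r/X^{r+1}|_i=
\begin{cases}e_{j,i}&\text{if }r=p^j,\\
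0&\text{if $r$ is not a power of $p$.}\end{cases}
\]
By Lemma~\ref{lem:suspension}, $X^r$ is $(r+u)$-connective, so $|X^r|_i=0$
for $r>i$. With $q=p^J$, the long exact homotopy sequences now give
\[
e_{J,n}=|X^q/X^{q+1}|_n\leq|X/X^q|_{n+1}+|X^{q+1}|_{n-1}+|X|_n
\leq\sum_{j<J}e_{j,n+1}+\sum_{j>J}e_{j,n-1}+|X|_n.
\]

\emph{The upper bound.} It remains to show that $|X|_n\leq h_n$. Give each
$m$-cell of $F$ and each of its degeneracies the \emph{size} $m+1$, and
extend the size additively to monomials. Let $\Phi^\omega F$ be the span
of the monomials of size at least $\omega$.

We claim that each $\Phi^\omega F$ is a simplicial ideal. By induction,
assume this for the $(m-1)$-skeleton, whose augmentation ideal we call
$I$. We must show that $d_0x\in\Phi^{m+1}$ for every $m$-cell $x$. In
simplicial degree $m-1$, the quotient $I^2/(I^2\cap\Phi^{m+1})$ is spanned
by monomials of size at most $m$ with at least two factors. The dimensions
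of the cells in such a monomial add up to at most $m-2$, so the monomial
is degenerate. Thus $\N_{m-1}$ of this quotient is zero. As
$d_0x\in\N_{m-1}(I^2)$, the claim follows.

The variables of $\Sigma^uF$ are copies of those of $F$, and we give them
the same sizes. The simplicial operators of the bar construction do not
lower size, so we get simplicial ideals $\Phi^\omega\subset\Sigma^uF$. By
Proposition~\ref{prop:model}(b), a variable of size $m+1$ maps into
$I(\Sigma^uG)^{\lceil m/s\rceil}$. Since $m/s\geq(m+1)/2s$, the ideal
$\Phi^{2sw}$ maps into $I(\Sigma^uG)^w$.

Take $w=s(n+1)$ and $\omega=2sw$. By Proposition~\ref{prop:model}(c) and
Lemma~\ref{lem:suspension}, $\pi_{u+n}(I(\Sigma^uG)^w)=0$. Since
$X\to I(\Sigma^uG)$ is a weak equivalence, the map
$\pi_{u+n}\Phi^\omega\to\pi_{u+n}X$ is zero. Therefore
$|X|_n\leq|X/\Phi^\omega|_n$.

The powers of $X$ induce a finite filtration on $X/\Phi^\omega$. Its
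associated graded is the sum of those terms $\bigotimes_x\Sym_k^{r_x}W_x$
for which $0<\sum r_x(\dim x+1)<\omega$. Counting as before,
\[
|X/\Phi^\omega|_n\leq\sum_{j,m\,:\,p^j(m+1)<2s^2(n+1)}b_m\,a_{j,n-m}.
\]
This is at most $h_n$ if $C=4s^2$.
\end{proof}

\subsection{Exponential growth}
For $J\geq1$, define $t_J\in(0,1)$ by $t_J^{2p^J}=1/2$. At this point one
of the series \eqref{eq:poincare} outweighs all the others together.

\begin{lemma}\label{lem:peak}
Write $t=t_J$ and $A_j=A_j(t)$.
\begin{enumerate}[\rm(a)]
\item $A_{J-l}\leq2^{-l}A_J$ for $0\leq l\leq J$.
\item $t^{-1}\sum_{j\neq J}A_j\leq0.97\,A_J$ for $J\gg0$.
\item $\sum_ii\,a_{j,i}t^i\leq6p^9J\,p^jA_j$ whenever $j\geq J-9\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $y_j=t^{-2p^j}=2^{p^{j-J}}$. By \eqref{eq:poincare}, for $j\geq1$,
\[
\rho_j:=\frac{A_j}{A_{j-1}}
=\frac{t^{2p^j-2p^{j-1}}(1+t^{2p^{j-1}-1})}{1-t^{2p^j-2}}
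=\frac{y_{j-1}+t^{-1}}{y_j-t^{-2}}\geq\frac{y_{j-1}+1}{y_j-1}.
\]
The middle expression shows that $\rho_j$ decreases with $j$. We have
$\rho_J\geq1+2^{1/p}$. For $j<J$ we have $y_j-1\leq2^{1/p}-1\leq1/p$, so
$\rho_j\geq2p$. This proves (a).

As $J\to\infty$, we have $t\to1$, $\rho_{J+1}\to3/(2^p-1)$ and
$\rho_{J+2}\to(2^p+1)/(2^{p^2}-1)$. The last number is at most $9/511$.
Summing geometric series gives
\[
\limsup_{J\to\infty}\sum_{j\neq J}\frac{A_j}{A_J}\leq
\frac1{1+2^{1/p}}\cdot\frac{2p}{2p-1}+\frac3{2^p-1}\cdot\frac{511}{502}.
\]
For $p=3$ the right side is less than $0.532+0.437=0.969$. For $p\geq5$ it
is less than $5/9+1/10$. This proves (b).

For (c), take the logarithmic derivative of \eqref{eq:poincare}. For $x>0$
we have $xt^x/(1-t^x)\leq1/\log(1/t)\leq3p^J$. Hence
\[
\frac{tA_j'(t)}{A_j(t)}\leq2(p^j-1)+\sum_{l=1}^j2p^{l-1}+3jp^J
\leq3p^j+3jp^J.
\]
Finally, $jp^{J-j}\leq p^9J$ for $j\geq J-9\geq1$.
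\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
We keep the notation $t=t_J$ and $A_j=A_j(t)$, with $J$ large. By
Lemma~\ref{lem:peak}(b), $\sum_jA_j\leq2A_J$. Put
\[
\sigma(x)=\sum_{m\leq x}b_m,\qquad B_N=\sum_{m\leq N}b_mt^m.
\]

\emph{Step 1: the error term.} From the definition of $h_n$,
\[
\sum_{n=1}^Nh_nt^n\leq\sum_{m\leq N}b_mt^m\eta_m,\qquad\text{where}\quad
\eta_m=\sum_{j,i\,:\,p^jm\leq C(m+i)}a_{j,i}t^i.
\]
Always $\eta_m\leq2A_J$. For large $m$ we can do better. The terms with
$j\leq J-10$ contribute at most $2^{-9}A_J$, by Lemma~\ref{lem:peak}(a).
If $j\geq J-9$ and $J$ is large, then $p^j\geq2C$, so the condition
$p^jm\leq C(m+i)$ forces $i\geq p^jm/2C$. By Lemma~\ref{lem:peak}(c),
these terms contribute at most
\[
\sum_{j\geq J-9}\frac{2C}{p^jm}\sum_ii\,a_{j,i}t^i
\leq\frac{24Cp^9J}{m}A_J.
\]
So for $J\gg0$ we have $\eta_m\leq A_J/200$ for all $m>J^2$. Therefore,
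for all $N$,
\begin{equation}\label{eq:error}
\sum_{n=1}^Nh_nt^n\leq A_J\bigl(B_N/200+2\sigma(J^2)\bigr).
\end{equation}

\emph{Step 2: the choice of $J$.} There are arbitrarily large $J$ with
$\sigma(p^J)\geq800\,\sigma(J^2)$. Otherwise, for all large $J$,
\[
\sigma(p^{1000J})\leq800\,\sigma(10^6J^2)\leq800\,\sigma(p^J).
\]
Then $\sigma(p^{1000^rJ})\leq800^r\sigma(p^J)$ for all $r$, contrary to
the logarithmic lower bound of Theorem~\ref{thm:gaps}.

Fix such a $J$, large enough for Step 1 and Lemma~\ref{lem:peak}(b). For
$N\geq p^J$ we have $B_N\geq t^{p^J}\sigma(p^J)\geq400\,\sigma(J^2)$. So
\eqref{eq:error} gives
\begin{equation}\label{eq:error2}
\sum_{n=1}^Nh_nt^n\leq0.01\,A_JB_N\qquad\text{for }N\geq p^J.
\end{equation}

\emph{Step 3: conclusion.} Choose $g$ with
$\sum_{i<g}a_{J,i}t^i\geq0.99A_J$. Multiply \eqref{eq:morse} by $t^n$ and
sum over $1\leq n\leq N$. The left side is at least $0.99A_JB_{N+1-g}$.
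The first two terms on the right add up to at most
$t^{-1}B_{N+1}\sum_{j\neq J}A_j$. By Lemma~\ref{lem:peak}(b) and
\eqref{eq:error2},
\[
0.99\,B_{N+1-g}\leq0.98\,B_{N+1}\qquad\text{for }N\geq p^J.
\]
Put $n=N+1-g$. For all $n\gg0$ we obtain
\[
t^n(b_{n+1}+\dots+b_{n+g})\geq B_{n+g}-B_n\geq B_n/98.
\]
The numbers $B_n$ are nondecreasing and eventually positive. So the
theorem holds for any $\alpha$ with $1<\alpha<1/t$.
\end{proof}

\section{Future work}

We have not proved Theorem~\ref{intro:growth} for $p=2$. The obstacle is
Lemma~\ref{lem:peak}(b): for $p=2$ and $t$ near $1$, numerical evaluation
indicates that no single series $A_j(t)$ accounts for half of their sum.
In residue characteristic $2$ we therefore obtain only
Theorems~\ref{intro:vanishing} and~\ref{intro:gaps}. We also do not know
whether one can take $g=1$ in Theorem~\ref{intro:growth}, which would show
that $b_n\neq0$ for all large $n$. Finally, our arguments give no
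information about Noetherian $\Q$-algebras.

\end{document}
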